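\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ov}{\overline}
\newcommand{\hf}{\tfrac12}
\newcommand{\sm}[1]{\left[\begin{smallmatrix}#1\end{smallmatrix}\right]}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Ad}{Ad}
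\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A $p$-adic $L$-function from the Hermitian Ikeda lift]{A $p$-adic Rankin--Selberg $L$-function from the Hermitian Ikeda lift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33, 11F55, 11F67}
\keywords{$p$-adic $L$-functions, Hermitian Ikeda lift, pullback formula}

\begin{abstract}
Let $K$ be an imaginary quadratic field, $\sigma$ an automorphic representation with generic parameter of a definite unitary group in $n$ variables, and $f$ a newform without CM by $K$ whose finite components are principal series. We prove an exact formula relating the pullback to $\U(n)\times\U(n)$ of the Hermitian Ikeda lift of $f$ to the central value of the $\GL(n)\times\GL(2)$ $L$-function of $\sigma$ and $f$ over $K$. For an odd prime $p$ split in $K$ we then construct a bounded $p$-adic $L$-function interpolating these values, and show that it is non-zero. The form $f$ varies over the whole $p$-adic Hecke algebra, $\sigma$ may vary in any $p$-adic family, and neither is required to be ordinary or of finite slope.
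\end{abstract}

\maketitle

\section{Introduction}

Beginning with Katz \cite{Kat}, many $p$-adic $L$-functions have been obtained by evaluating a family of holomorphic Eisenstein series at CM points, or by pulling it back to a smaller Shimura variety. On $\U(n,n)$ this is the doubling method, and it produces the standard $p$-adic $L$-function of $\U(n)$ \cite{EHLS}. For $n=1$ one can use a cusp form instead. Waldspurger's formula then replaces the unfolding, and the outcome is the $p$-adic Rankin--Selberg $L$-function of Bertolini, Darmon and Prasanna \cite{BDP}.

In higher rank the cusp forms closest to Eisenstein series are the Maass and Ikeda lifts. Berger and Klosin \cite{BK} lifted a Hida family to a family of Hermitian Maass forms on $\U(2,2)$, and proposed to derive $p$-adic Rankin--Selberg $L$-functions from it by means of Atobe's pullback formula \cite{Ato15}. For the Saito--Kurokawa lift a construction of this type, based on Ichino's formula \cite{Ich}, is given in \cite{CV}. All of this concerns degree two. In arbitrary degree a pullback formula was conjectured by Ikeda \cite{Ike06} in the Siegel case, and Hermitian pullbacks were studied by Atobe and Kojima \cite{AK}.

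In this paper we obtain both the pullback formula and the $p$-adic $L$-function in every degree, for definite unitary groups. Let $K$ be any imaginary quadratic field, $G$ a definite unitary group in $n$ variables split over $K$, and $\sigma$ an automorphic representation of $G$ with generic parameter. Let $f$ be a newform of weight $k\geq2$ without CM by $K$, whose representation $\pi$ is a principal series at every finite place. This last condition holds in level one and for the forms lifted in \cite{BK}. An Ikeda lift $F_\Phi$ of $f$ to $\U(n,n)$ depends on a Hecke character $\chi$ of $K$ and a vector $\Phi$, and its restriction to $G\times G$ is the kernel of an operator $T_\Phi$. We prove (Theorem \ref{pullback}) that for $\varphi\in\sigma$
$$\|T_\Phi\varphi\|^2=\frac{L^S(\hf,\BC(\sigma)\times\BC(\pi)\otimes\chi)}{\prod_{i=1}^nL^S(i,\eta^i)}\int_{G(\Q_S)}\langle(1,g)\Phi_S,\Phi_S\rangle\langle\sigma(g)\varphi,\varphi\rangle\,dg,$$
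where $\eta$ is the quadratic character of $K$. For $p$ odd and split in $K$ we then construct (Theorem \ref{main}) a single bounded operator on the space of all $p$-adic automorphic forms on $G$, with coefficients in the $p$-adic Hecke algebra of $\GL(2)$, whose eigenvalues are these central values multiplied by explicit gamma factors, CM periods and a factor at $p$. In particular each $\sigma$ in the relevant range of weights has a $p$-adic $L$-function on the full $p$-adic Hecke algebra of $\GL(2)$. We prove that it is non-zero by specializing it to an Eisenstein series (Theorem \ref{nonzero}).

The known $p$-adic $L$-functions for central values on products of unitary groups, such as those of Liu \cite{Liu} for $\U(n)\times\U(n+1)$ and of Hsieh and Yamana \cite{HY} for $\U(3)\times\U(2)$, concern interlacing weights and ordinary forms. Our weights lie at the other extreme, where the Hodge--Tate weights at a prime above $p$ all have the same sign. Loeffler \cite{Loe} has predicted that a $p$-adic $L$-function should extend to the largest family on which the Panchishkin condition persists, and has proved this for products of copies of $\GL(2)$. In our range that condition is empty, and Theorem \ref{main} is a conjugate self-dual result of this kind in unbounded rank. For $n=1$ it is a version of \cite{BDP}, and for $n=2$ the $L$-function is a triple product. For $n\geq3$ we know of no earlier construction in this range, even for ordinary forms.

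There are two main difficulties. The first is that a cusp form cannot be unfolded. Atobe \cite{Ato20} observed that Ikeda lifts satisfy seesaw identities. In the Siegel case he used them to deduce non-vanishing statements from the Gan--Gross--Prasad conjecture and an auxiliary hypothesis. We follow this idea, but with exact constants, in the manner of Xue \cite{Xue}. A Bessel seesaw and a Fourier--Jacobi seesaw relate the pullbacks in degrees $n+1$ and $n$ to the same form on $\U(n+1,1)$, whose unknown norm cancels. The auxiliary representations are supplied by a globalization argument of Burger--Sarnak type (cf.\ \cite{Pra}). The Ichino--Ikeda formulas we need are theorems of \cite{BPCZ} and \cite{BLX}, and like those papers we use the endoscopic classification \cite{Mok,KMSW}.

The second difficulty, met in another form in \cite{BK}, is that the formula involves complex conjugation, which is not $p$-adically continuous. We show that the adjoint of $T_\Phi$ is again the pullback of a holomorphic Ikeda lift, and we interpolate the composite of the two operators. Instead of $p$-stabilizing we discard all Fourier coefficients whose index is singular modulo $p$, which is why no slope condition appears.

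The paper is organized as follows. In section \ref{s2} we present the Ikeda lift in a form which makes its Fourier--Jacobi coefficients explicit. Section \ref{s3} contains the local theory of the pullback, and in section \ref{s4} we prove the pullback formula. Section \ref{s5} interpolates the lift. In section \ref{s6} we construct the $p$-adic $L$-function and prove that it is non-zero.

\section{The Ikeda lift and its Fourier--Jacobi coefficients}\label{s2}

Let $K=\Q(\delta)\subset\C$ have discriminant $-D_K$, where $\delta=i\sqrt{D_K}$. Write $\mathrm N$ for the norm, $|\cdot|_K=|\mathrm N(\cdot)|$, $a^*={}^t\ov a$ and $e[z]=e^{2\pi iz}$. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e[x]$, and let $\mS_n$ be the space of Hermitian $n\times n$ matrices. We give $\Q_v$, $K_v$ and $\mS_n(\Q_v)$ their self-dual measures. For a group $G$ we put $[G]=G(\Q)\backslash G(\A)$ and use the Tamagawa measure. Set
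$$w_n=\begin{bmatrix}0&-I_n\\I_n&0\end{bmatrix},\qquad \mm(a)=\begin{bmatrix}a&0\\0&a^{*-1}\end{bmatrix},\qquad \nn(b)=\begin{bmatrix}I_n&b\\0&I_n\end{bmatrix}.$$
Let $H_n=\U(n,n)=\{h\mid h^*w_nh=w_n\}$, with Siegel parabolic $P_n=\{\mm(a)\nn(b)\}$. It acts on the Hermitian upper half space $\mathbf H_n$, with automorphy factor $j(\sm{a&b\\c&d},Z)=\det(cZ+d)$.

Let $f$ be a newform of weight $k\geq2$ without CM by $K$. Let $\pi$ be its unitary automorphic representation and $\omega_\pi$ the central character. \emph{Throughout we assume that at every finite place $\pi_v$ is a principal series}, induced from an ordered pair of characters $(\alpha_v,\beta_v)$. These are unitary by the Ramanujan bound. Fix a Hecke character $\mu$ of $K$ with $\mu|_{\A^\times}=\eta$ and $\mu_\infty(z)=(z/|z|)^{-1}$. Fix also unitary Hecke characters $\chi_n$ with $\chi_{n+1}=\chi_n\mu$ and
\begin{equation}\label{chi}
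\chi_n|_{\A^\times}=\omega_\pi^{-1}\eta^{n-1},\qquad\chi_{n,\infty}(z)=(z/|z|)^{-\ell},\qquad\ell:=k+n-1.
\end{equation}
Then $\tau_n:=\BC(\pi)\otimes\chi_n$ is cuspidal and conjugate self-dual of sign $(-1)^n$. At a finite place it is induced from $\xi_n:=\chi_{n,v}\cdot(\alpha_v\circ\mathrm N)$ and $\xi_n^{-c}=\chi_{n,v}\cdot(\beta_v\circ\mathrm N)$.

\subsection{The local representations}
Let $v$ be finite and let $I_n(\xi_n)=\Ind_{P_n}^{H_n}(\xi_n\circ\det)$ (normalized induction). To a section $s$ we attach the function
$$\Phi_s(B)=\beta_v(\det B)\int_{\mS_n(\Q_v)}s(w_n\nn(b))\psi(-\tr Bb)\,db,\qquad\det B\neq0.$$
The function $s(w_n\nn(b))$ is square integrable and is invariant under $b\mapsto aba^*$ for $a$ near $1$. So its Fourier transform is locally constant on the non-singular matrices. Consequently the integral is \emph{stable}: it has the same value over all large lattices, locally uniformly in $B$.

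Let $\Pi_{n,v}\cong I_n(\xi_n)$ be the space of the $\Phi_s$. It is unitary for $\langle\Phi,\Phi'\rangle=\int\Phi\ov{\Phi'}dB$, and it contains all locally constant functions with compact support in $\det B\neq0$. A change of variables and (\ref{chi}) give
\begin{equation}\label{action}
\begin{split}
(\nn(b)\Phi)(B)&=\psi(\tr Bb)\Phi(B),\\
(\mm(a)\Phi)(B)&=\chi_n(\det a)|\det a|_K^{n/2}\Phi(a^*Ba).
\end{split}
\end{equation}
If $K$, $\pi$ and $\chi_n$ are unramified at $v=q$, let $s^\circ$ be the spherical section with $s^\circ(1)=\prod_{i=1}^nL(i,\xi_n|_{\Q_q^\times}\eta^{n-i})$, and put $\Phi^\circ=\Phi_{s^\circ}$. By the theory of the Siegel series \cite[\S2]{Ike08}, $\Phi^\circ$ is supported on integral $B$, and
\begin{equation}\label{siegel}
\Phi^\circ(B)=\tilde F_B(\alpha_q(q),\beta_q(q)).
\end{equation}
Here $\tilde F_B\in\Z[1/q][X,Y]$ is independent of $f$, homogeneous of degree $\val_q\det B$, and equal to $1$ when this degree is $0$. The functional equation of the Siegel series says that $\tilde F_B$ is symmetric.

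For $v=\infty$ and $Z\in\mathbf H_n$ put $\Phi_Z(B)=\det B^{(k-1)/2}e[\tr BZ]$ if $B>0$, and $\Phi_Z(B)=0$ otherwise. Then
\begin{equation}\label{gamma}
\langle\Phi_Z,\Phi_W\rangle=(2\pi)^{n(n-1)/2}\prod_{i=1}^n\Gamma(\ell-i+1)\cdot\det(-2\pi i(Z-W^*))^{-\ell}.
\end{equation}
Hence $h\Phi_Z=j(h,Z)^{-\ell}\Phi_{hZ}$ defines a unitary action of $H_n(\R)$, which satisfies (\ref{action}). We let $\Pi_{n,\infty}$ be the span of the $\Phi_Z$ and their derivatives in $Z$. Finally let $\Pi_n=\otimes'_v\Pi_{n,v}$, restricted with respect to the $\Phi^\circ$, and $\Pi_0=\C$.

\subsection{Theta decomposition}
Write $K^{2n+2}=\mathbb H\oplus K^{2n}$, where the hyperbolic plane $\mathbb H$ is spanned by the first vectors $e_0,f_0$ of the two blocks. Let $\mN$ be the unipotent radical of the stabilizer of $Ke_0$ in $H_{n+1}$. It is a Heisenberg group with center $\mZ\cong\mathbf G_a$, and $J_n=\mN\rtimes H_n$ is the Jacobi group. For $t\in\Q_v^\times$ let $\omega_t$ be the Weil representation of $J_n(\Q_v)$ attached to $\psi(t\,\cdot)$ and $\mu$. It acts on Schwartz functions of a row vector $x\in K_v^n$ by
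\begin{align*}
\omega_t(\mm(\sm{1&y\\0&a}))\phi(x)&=\mu(\det a)|\det a|_K^{1/2}\phi(y+xa),\\
\omega_t(\nn(\sm{z&y\\y^*&b}))\phi(x)&=\psi(t(z+xy^*+yx^*+xbx^*))\phi(x),
\end{align*}
and $w_n$ acts by a Fourier transform. For $\Phi\in\Pi_{n+1,v}$ define
$$(R_t\Phi)(B,x)=\Phi\left(\begin{bmatrix}t&tx\\tx^*&B+tx^*x\end{bmatrix}\right).$$

\begin{prop}\label{FJ}
The map $R_t$ sends $\Pi_{n+1,v}$ to $\Pi_{n,v}\otimes\omega_t$ and commutes with $J_n(\Q_v)$. If all data are unramified, then $R_t\Phi^\circ$ is the product of $\Phi^\circ$ and the characteristic function of the integral vectors. Moreover
\begin{equation}\label{planch}
\int_{\mZ}\langle z\Phi,\Phi'\rangle\psi(-tz)\,dz=|t|_K^n\langle R_t\Phi,R_t\Phi'\rangle,
\end{equation}
where the integral is stable for finite $v$ and converges absolutely for $v=\infty$.
\end{prop}

\begin{proof}
Let $v$ be finite. As $\Phi$ is fixed by an open subgroup of $\mN$, (\ref{action}) shows that $R_t\Phi$ is a finite sum of functions of $B$ times Schwartz functions of $x$. So it is enough to study its inner products in $x$ with Schwartz functions $\phi$. Write $w_{n+1}=w_{\mathbb H}w_n$, let $\mN_0=\{\nn(\sm{0&y\\y^*&0})\}$, and for $s\in I_{n+1}(\xi_{n+1})$ put
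$$s_\phi(h)=\int_{\mN_0\backslash\mN}s(w_{\mathbb H}uh)\,\ov{(\omega_t(uh)\phi)(0)}\,du,\qquad h\in H_n(\Q_v).$$
The integral over $\mZ$ is stable, and what remains has compact support. Conjugating $u$ by $P_n$ shows that $s_\phi\in I_n(\xi_n)$: the characters multiply to $\xi_{n+1}\mu^{-1}=\xi_n$, and the exponents of $|\det a|_K$ add up to $\frac{n+1}2+\frac12-1$. Clearly $(js)_{\omega_t(j)\phi}=hs_\phi$ for $j=uh\in J_n$.

Now take $h=w_n\nn(b)$ and conjugate $u$ by $w_n$. Since $(\omega_t(w_n)\phi)(0)$ is a constant times $\int\phi$, we find that $s_\phi(w_n\nn(b))$ is a non-zero constant times
$$\iint s(w_{n+1}\nn(\sm{z&y\\y^*&b}))\int\ov{\phi(x)}\,\psi(-t(z+xy^*+yx^*+xbx^*))\,dx\,dy\,dz.$$
Integrating against $\psi(-\tr Bb)$ over large lattices gives
$$\Phi_{s_\phi}(B)=c\int(R_t\Phi_s)(B,x)\ov{\phi(x)}\,dx$$
with $c\neq0$ independent of $s$, $\phi$ and $B$. This proves the first claim. The second follows, because the $J_n(\Z_v)$-invariants of $\Pi_{n,v}\otimes\omega_t$ form a line and both sides equal $1$ at $(I_n,0)$.

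For $v=\infty$ we have $R_t=0$ if $t<0$. If $t>0$ and $Z=\sm{z_0&z\\w&Z'}$, then $R_t\Phi_Z=t^{(k-1)/2}\Phi_{Z'}\otimes\phi_Z$, where $\phi_Z(x)=e[t(z_0+xw+zx^*+xZ'x^*)]$. The equivariance is the classical formula $\omega_t(h)\phi_Z=j(h,Z)^{-1}\phi_{hZ}$ for $h\in J_n(\R)$.

Finally $z\mapsto\langle z\Phi,\Phi'\rangle$ is the Fourier transform of the integrable function $t\mapsto|t|_K^n\langle R_t\Phi,R_t\Phi'\rangle$. For finite $v$ this function is locally constant on $t\neq0$. For $v=\infty$ it is continuous there, and its transform is $O(|z|^{-2})$ by (\ref{gamma}). So (\ref{planch}) is Fourier inversion.
\end{proof}

The lift in the next theorem is due to Ikeda \cite{Ike08}, and in its representation-theoretic form to Yamana \cite{Yam20} and Takeda \cite{Tak}. For $n=2$ it is the Hermitian Maass lift. We include the proof, which follows \cite{Yam20}, because we need compatible normalizations in all degrees.

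\begin{thm}\label{lift}
For $\Phi\in\Pi_n$ the series $F_\Phi(h)=\sum_{B\in\mS_n(\Q),\,B>0}(h\Phi)(B)$ is a cusp form on $H_n(\A)$. If $\Phi\in\Pi_{n+1}$, $t\in\Q^\times$ and $R_t\Phi=\sum\Phi_i\otimes\phi_i$, then
\begin{equation}\label{globalFJ}
\int_{[\mZ]}F_\Phi(zuh)\psi(-tz)\,dz=\sum_iF_{\Phi_i}(h)\theta_{\phi_i}(uh),\qquad uh\in J_n(\A),
\end{equation}
where $\theta_\phi(j)=\sum_{x\in K^n}\omega_t(j)\phi(x)$.
\end{thm}

\begin{proof}
At a prime $q$ the function $\Phi_q$ is supported in a lattice. By (\ref{action}) and Hensel's lemma it is constant on $B+q^{c}(\det B)^2\mS_n(\Z_q)$, with $c$ bounded independently of $q$. Thus $|\Phi_q(B)|\leq\|\Phi_q\|\,|q^c\det B^2|_q^{-n^2/2}$, up to a constant at the primes dividing $D_K$. The norms $\|\Phi^\circ\|$ are bounded, and $\Phi^\circ(B)=1$ for unimodular $B$. So $\prod_q\Phi_q(B)$ grows polynomially and the series converges.

For $n=1$ the functions $|B|^{1/2}\Phi_q(B)$ form the Kirillov model of $\pi_q$, and $F_\Phi$ is the restriction of a cusp form in the representation $\pi\boxtimes\chi_1^{-c}$ of $\GU(1,1)$. For $\Phi\in\Pi_{n+1}$, collecting terms according to the upper left entry of $B$ gives (\ref{globalFJ}) by Proposition \ref{FJ}. By induction $F_\Phi$ is therefore invariant under $H_n(\Q)$. It is invariant under $P_{n+1}(\Q)$ by (\ref{action}), and for $n\geq1$ these two groups generate $H_{n+1}(\Q)$. Only positive definite $B$ occur, so $F_\Phi$ is cuspidal.
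\end{proof}

\section{Some local properties of the pullback}\label{s3}

Let $A$ be a diagonal $n\times n$ matrix with positive rational entries, and let $G=\{g\mid g^*Ag=A\}$. Every definite unitary group split over $K$ is of this form. Put
$$\varsigma=\begin{bmatrix}\delta A&\delta A\\-I_n&I_n\end{bmatrix},\qquad(g,h):=\varsigma\begin{bmatrix}h&0\\0&g\end{bmatrix}\varsigma^{-1}\in H_n\quad(g,h\in G).$$
This embeds $G\times G$ in $H_n$. The last $n$ and the first $n$ columns of $\varsigma$ span orthogonal subspaces $V$ and $V^-$, with Gram matrices $2\delta A$ and $-2\delta A$. We write $G=\U(V)$ and $G^-=\U(V^-)$ for the two factors. Note that $(g,g)=\mm(AgA^{-1})$. We factor the Tamagawa measure so that $G(\R)$ and the groups $G(\Z_v)$ with $v\neq2$ have volume one. For a representation $\sigma$ of $G$ we abbreviate $\sigma\otimes(\chi_n\circ\det)$ to $\sigma\chi_n$.

Let $G_1$ and $G_1^-$ be the subgroups of $H_{n+1}$ attached in the same way to a matrix $\diag(a_0,A)$. Put $G'=\U(\mathbb H\oplus V^-)$. Let $Q'\subset G'$ be the stabilizer of $Ke_0$, let $\mN'\supset\mZ$ be its unipotent radical, and put $J'=\mN'\rtimes G^-$. Our two seesaws come from the inclusions
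$$G_1\times G_1^-\supset G\times G_1^-\subset G\times G',\qquad J_n\supset G\times J'\subset G\times G'.$$

\subsection{The real place}
The group $(G\times G^-)(\R)$ is the stabilizer of $Z_0=\delta A\in\mathbf H_n$. From now on we use only vectors of $\Pi_{n,\infty}$ which are finite under it. For $\zeta\in M_n(\C)$ near $0$ and a polynomial $P$ on $M_n(\C)$ put
$$e_\zeta=j(\varsigma,\zeta)^{-\ell}\Phi_{\varsigma\zeta},\qquad e_P=P(\partial)e_\zeta|_{\zeta=0},$$
where $P(\partial)$ is the constant coefficient operator with $P(\partial)e[\tr B\zeta]=P(B)e[\tr B\zeta]$. For $\lambda=(\lambda_1\geq\dots\geq\lambda_n\geq0)$ let $W_\lambda$ be the polynomial representation of $\GL_n$ of highest weight $\lambda$, and put $\nu_i=\lambda_i+n-i$. We say that $P$ has \emph{type} $\lambda$ if it is a sum of matrix coefficients of $W_\lambda$, and that $\sigma$ has \emph{weight} $\lambda$ if $\sigma_\infty\cong W_\lambda^\vee$.

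\begin{lemma}\label{arch}
The map $P\mapsto e_P$ is a bijection onto the finite vectors, and $(g,h)e_P=\det(g)^{-\ell}e_{P(g^{-1}\cdot\,h)}$. If $P$ has type $\lambda$, then $\|e_P\|^2=b_\lambda\int_{G(\R)}|P|^2$, where
\begin{equation}\label{blambda}
(-1)^{n\ell+|\lambda|}b_\lambda=c\,\pi^{n(n-1)/2}\,\frac{\prod_{i=1}^n\Gamma(\nu_i+1)\Gamma(\nu_i+k)}{(2\pi i)^{n\ell+2|\lambda|}\det(2\delta A)^{\ell}}
\end{equation}
and $c\in\Q^\times$ depends only on $n$.
\end{lemma}

\begin{proof}
The finite vectors are the products of $\Phi_{Z_0}$ with polynomials in $B$, and $e_P$ is such a product with leading term that of $P(2\delta BA)$. The second claim follows from $(g,h)e_\zeta=\det(g)^{-\ell}e_{h\zeta g^{-1}}$. Put $\zeta^\dagger=A^{-1}\zeta^*A$. By (\ref{gamma}) we have $\langle e_\zeta,e_{\zeta'}\rangle=\|\Phi_{Z_0}\|^2\det(1-\zeta'^\dagger\zeta)^{-\ell}$.

Write $(x)_\lambda=\prod_i\Gamma(x+\lambda_i-i+1)/\Gamma(x-i+1)$. By \cite[\S3]{FK} the part of type $\lambda$ of $\det(1-X)^{-\ell}$ is $(\ell)_\lambda$ times that of $\exp(\tr X)$. Also, on type $\lambda$ the Fock inner product is $(n)_\lambda$ times that of $L^2(G(\R))$. So $b_\lambda=(2\pi)^{-2|\lambda|}(\ell)_\lambda(n)_\lambda\|\Phi_{Z_0}\|^2$, which is (\ref{blambda}).
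\end{proof}

\subsection{Coinvariants}
Let $\sigma_v$ and $\rho_v$ be irreducible tempered representations of $G(\Q_v)$. Let $\Theta_0(\sigma_v)$ be the $G^-$-coinvariants of $\Pi_{n,v}\otimes\sigma_v$, a representation of $G(\Q_v)$. Let $\Theta_1(\rho_v)$ be the $G$-coinvariants of $\Pi_{n+1,v}\otimes\rho_v$, a representation of $G'(\Q_v)$. Put
$$\sigma_v(\Phi_s)=\int_{G(\Q_v)}s((1,g))\sigma_v(g)\,dg,\qquad\sigma_\infty(e_P)=\int_{G(\R)}P(g)\sigma_\infty(g)\,dg.$$
The first is the doubling integral. It converges absolutely, because
\begin{equation}\label{conv}
\int|s((1,g))|\,\Xi(g)\,dg<\infty\qquad\text{for }s\in I_n(\xi|\cdot|_K^z),\ \xi\text{ unitary},\ z\geq0,
\end{equation}
where $\Xi$ is the Harish-Chandra function of $G(\Q_v)$ \cite[Lemma 7.2]{Yam14}.

\begin{prop}\label{coinv}
For $i=0,1$ the integral $\int\langle gy,y'\rangle dg$, taken over the group whose coinvariants are formed, defines an invariant inner product on $\Theta_i$. Furthermore:
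\begin{enumerate}
\item $\Theta_0(\sigma_\infty)=0$ unless $\sigma_\infty\cong W_\lambda^\vee$ for some $\lambda$. In all other cases $\Phi\otimes\varphi\mapsto\sigma_v(\Phi)\varphi$ induces an isomorphism $\Theta_0(\sigma_v)\cong\sigma_v\chi_n$. The inner product is $c_v$ times that of $\sigma_v$, where $c_\infty=b_\lambda$ and, for finite $v$, $c_v>0$ is an algebraic number depending only on $A$.
\item $\Theta_1(\rho_v)$ is a finite sum of irreducible tempered representations with base change $\tau_{n+1,v}\boxplus\BC(\rho_v\chi_{n+1})$.
\item If $v\nmid2D_K$, $A\in\GL_n(\Z_v)$ and $\pi_v,\chi_{n,v},\sigma_v$ are unramified, then for a spherical unit vector $\varphi^\circ$ the image of $\Phi^\circ\otimes\varphi^\circ$ in $\Theta_0(\sigma_v)$ has squared norm
$$L(\hf,\BC(\sigma_v)\times\tau_{n,v})\Big/\prod_{i=1}^nL(i,\eta_v^i).$$
For unramified data the corresponding vector of $\Theta_1(\rho_v)$ spans the line of spherical vectors.
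\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be finite. We treat $\Theta_1$ with $m=n+1$. The case of $\Theta_0$ is the same with $m=n$ and the two factors exchanged. The orbit under $G\times G'$ of a Lagrangian $X\subset K_v^{2m}$ is determined by the rank of $X\cap V$ (by the two ranks if $v$ splits), and the orbits filter $I_m(\xi_m)$. Suppose that a rank $r$ is positive. As a representation of $G$ the corresponding subquotient is induced from the stabilizer of $X\cap V$, and the center of the factor $\GL_r$ acts on the inducing data with absolute value $|\det|^{(m-n+r)/2}$. This exponent is positive. By the second adjointness and Casselman's criterion the subquotient has no non-zero map to a tempered representation. So the sections supported on the open orbit already surject onto the coinvariants.

The open orbit is that of the base point, and these sections form $C_c^\infty(G)$ if $m=n$ and $\Ind_{Q'}^{G'}(\xi_{n+1}\otimes C_c^\infty(G))$ if $m=n+1$. Their coinvariants are $\sigma_v\chi_n$ and $\Ind_{Q'}^{G'}(\xi_{n+1}\otimes\rho_v\chi_{n+1})$. The projections are $\sigma_v(\Phi_s)\varphi$ and $h\mapsto\int s((g,h))\rho_v(g)\varphi\,dg$, and by (\ref{conv}) they extend to all sections. This identifies $\Theta_0$ and $\Theta_1$. Up to a constant, the inner product of $I_m(\xi_m)$ is the integral over the open orbit. Unfolding shows that $\int\langle gy,y'\rangle dg$ is this constant times the inner product of the projections. This proves (1) and (2) for finite $v$.

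In (3), each residue class of $(P_n\backslash H_n)(\Z_q)$ has mass $q^{-n^2}$, and the $G(\Z_q)$-orbit of the base point consists of $\#G(\mathbf F_q)$ classes. So $c_v=\prod_iL(i,\eta_v^i)^{-1}$. By the unramified doubling computation \cite{Li} we have $\sigma_v(\Phi^\circ)\varphi^\circ=L(\hf,\BC(\sigma_v)\otimes\xi_n)\varphi^\circ$, and the complex conjugate of this factor is $L(\hf,\BC(\sigma_v)\otimes\xi_n^{-c})$. For $\Theta_1$ the same computation gives a non-zero multiple of $L(1,\BC(\rho_v)\otimes\xi_{n+1})$.

For $v=\infty$, (1) follows from Lemma \ref{arch}. For (2) we argue as in \cite{JV}. Consider the $e_P\in\Pi_{n+1,\infty}$ with $P$ depending only on the last $n$ rows of the matrix. These are lowest weight vectors for $G'$. They generate $\Pi_{n+1,\infty}$ freely under the raising operators of $G'$, which multiply $P$ by the entries of the first row. By Cauchy's formula $\Theta_1(\rho_\infty)$ vanishes unless $\rho_\infty\chi_{n+1}\cong W_\lambda$ for some $\lambda$, and it is then the generalized Verma module with lowest type $(\lambda_1,\dots,\lambda_n,0;-k-n)$. This is the holomorphic discrete series with Harish-Chandra parameter
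$$\left(\lambda_1+\tfrac{n-1}2,\ \dots,\ \lambda_n-\tfrac{n-1}2,\ -\tfrac{k+n}2+\tfrac{k-1}2;\ -\tfrac{k+n}2-\tfrac{k-1}2\right),$$
which has the stated base change.
\end{proof}

\subsection{The local seesaw identities}
The restriction of $\omega_t$ to $G\times J'$ is $\omega^+\otimes\omega^-$, where $\omega^+$ and $\omega^-$ are the Weil representations of $G$ and $J'$ attached to $\psi(t\,\cdot)$ and $\mu$. We will use three kinds of local periods $I_v(y)=\int\langle hy,y\rangle dh$, for tempered representations $\sigma_1,\sigma_2$ of unitary groups of dimensions $m_1\geq m_2$:
\begin{itemize}
\item $m_1=m_2+1$, $y\in\sigma_1\otimes\sigma_2$, and $h$ runs over the smaller group;
\item both groups are $G$, $y\in\sigma_1\otimes\sigma_2\otimes\omega^+$, and $h$ runs over $G$;
\item the groups are $G'$ and $G^-$, $y\in\sigma_1\otimes\sigma_2\otimes\ov{\omega^-}$, and $h$ runs over $J'$.
\end{itemize}
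The first two converge absolutely, even when the coefficients of $\sigma_1$ and $\sigma_2$ are replaced by Harish-Chandra functions. The third is defined by continuous extension from compactly supported to tempered functions on the group (see \cite{Boi,BLX}). On $\mN'/\mZ$ we use the measure self-dual for $\psi(t\,\cdot)$. We give $\Theta_0$ and $\Theta_1$ the inner products of Proposition \ref{coinv}.

\begin{prop}\label{seesaw}
Let $\sigma_v$, $\rho_v$ and $\sigma_v'$ be irreducible tempered representations of $G_1^-$, $G$ and $G^-$.
\begin{enumerate}
\item Let $y\in\Pi_{n+1,v}\otimes\rho_v\otimes\sigma_v$ have images $y_0\in\Theta_0(\sigma_v)\otimes\rho_v$ and $y_1\in\Theta_1(\rho_v)\otimes\sigma_v$. Then $I_v(y_1)=I_v(y_0)$.
\item Let $y\in\Pi_{n+1,v}\otimes\rho_v\otimes\sigma_v'\otimes\ov{\omega^-}$ have image $y_1\in\Theta_1(\rho_v)\otimes\sigma_v'\otimes\ov{\omega^-}$. Let $y_0\in\Theta_0(\sigma_v')\otimes\rho_v\otimes\omega^+$ be obtained from $y$ by applying $R_t$ and contracting $\omega^-$ with $\ov{\omega^-}$. Then $I_v(y_1)=|t|_K^nI_v(y_0)$.
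\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be finite. In any degree we have
$$|\langle(g,h)s,s'\rangle|\leq c_v\int|s((1,g^{-1}xh))\,s'((1,x))|\,dx.$$
Majorize $|s((1,\cdot))|$ and $|s'((1,\cdot))|$ by the finite sums of their two-sided translates under a special maximal compact subgroup $\mathcal K$. Then (\ref{conv}) and the identity $\int_{\mathcal K}\Xi(xuy)du=\Xi(x)\Xi(y)$ give
\begin{equation}\label{est}
\int|\langle(g,h)s,s'\rangle|\,\Xi(h)\,dh\ll\Xi(g).
\end{equation}
Applied to $G_1$, this shows that $\iint_{G\times G_1^-}\langle(g,h)y,y\rangle$ converges absolutely. The two orders of integration give (1).

For (2) we first compute $I_v(y_1)$ as an iterated integral over $\mZ$, $\mN'/\mZ$ and $G^-$, in this order. The torus $\mm(\diag(\Q_v^\times,I_n))$ commutes with $G\times G^-$ and acts on $\mZ$ by squares. So for fixed vectors the function $z\mapsto\langle z(g,h)s,s'\rangle$ is invariant under an open subgroup of $\Z_v^\times$ which does not depend on $g$ and $h$. Hence there is a lattice $\mZ_0$, also independent of $g$ and $h$, such that its integral against $\psi(-tz)$ over every non-trivial coset of $\mZ_0$ is zero. We may therefore move the stable integral over $\mZ$ inside the integral over $G$ which defines the inner product of $\Theta_1$, and apply (\ref{planch}). The integral over $\mN'/\mZ$ is then given by the orthogonality relation
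$$\int_{\mN'/\mZ}\langle\omega^-(uh)\phi_1,\phi_2\rangle\ov{\langle\omega^-(uh)\phi_3,\phi_4\rangle}\,du=\langle\phi_1,\phi_3\rangle\ov{\langle\phi_2,\phi_4\rangle}.$$
We are left with $|t|_K^n\int_{G^-}\int_G\langle(g,h)y',y'\rangle$, where $y'\in\Pi_{n,v}\otimes\omega^+\otimes\rho_v\otimes\sigma'_v$ is the contraction of $R_ty$. By (\ref{est}) this double integral converges absolutely, and in the other order it is $I_v(y_0)$.

It remains to see that the iterated integral is the regularized one. Suppose that $\phi_3$ and $\phi_4$ are fixed by a lattice $\Lambda\subset\mN'/\mZ$. Conjugating $u$ by $\Lambda\cap h\Lambda$ shows that $\langle\omega^-(uh)\phi_3,\phi_4\rangle=0$ unless $u\in\Lambda^\vee+h\Lambda^\vee$ modulo $\mZ$. So this coefficient is supported on the sets $\mZ\mN_1h\mN_1$, for a fixed compact open subgroup $\mN_1\subset\mN'$. Replace the coefficient of $\Theta_1$ by its average against $\psi(-tz)$ over a large lattice $\mZ_0$. This changes neither integral. By the previous paragraph the integrand is now supported on the sets $\mN_2h\mN_2$, where $\mN_2=\mZ_0\mN_1$ is compact.

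Exhaust $G'$ by compact open sets $\mathcal B_i$ which are bi-invariant under a fixed compact open subgroup containing $\mN_2$. The truncations of the coefficient to $\mathcal B_i$ converge to it in the space of tempered functions. So the regularized integral is $\lim_i\int_{G^-\cap\mathcal B_i}\int_{\mN'}$, which is the iterated integral.

For $v=\infty$ the groups $G$ and $G_1^-$ are compact and $\Theta_1$ is a discrete series or zero. All integrals converge absolutely, and the same computation applies.
\end{proof}

\section{The pullback formula}\label{s4}

\subsection{Periods on unitary groups}
A \emph{generic parameter} of dimension $m$ is an isobaric sum $\Lambda$ on $\GL_m(\A_K)$ of distinct cuspidal representations, each conjugate self-dual of sign $(-1)^{m-1}$. If there are $r$ of them, we put
$$\Ad^S(\Lambda)=2^rL^S(1,\Lambda,\As^{(-1)^m})\in\C^\times,\qquad\Delta_m^S=\prod_{i=1}^mL^S(i,\eta^i).$$
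We say that a cuspidal $\sigma$ has generic parameter if $\BC(\sigma)$ is one, and we write $\sigma$ for $\BC(\sigma)$ inside $L$-functions. We use the following facts from \cite{Mok,KMSW}. Such a $\sigma$ has multiplicity one, and $\sigma_v$ lies in the $L$-packet of $\BC(\sigma)_v$. On a definite group it is therefore tempered everywhere, by \cite{Car}. On a definite group base change is compatible with the split places \cite{Shi}, so a $\sigma$ which is supercuspidal at a split place has cuspidal base change.

Each of the three local periods has a global counterpart $\mP$, in which automorphic forms and theta functions are integrated over the corresponding adelic quotient. Let $I_S$ be the product of the local periods over $v\in S$, formed with the Petersson inner products.

\begin{thm}[{\cite[Theorems 1.1.5.1, 1.1.6.1]{BPCZ}, \cite{BLX}}]\label{GGP}
\
\begin{enumerate}
\item Let $\sigma_1,\sigma_2$ be cuspidal and tempered, with generic parameters. If $S$ is large and $y$ is unramified outside $S$, then
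$$|\mP(y)|^2=c(\sigma_1,\sigma_2)I_S(y),\qquad c(\sigma_1,\sigma_2):=\frac{\Delta_{m_1}^S\,L^S(\hf,\sigma_1\times\sigma_2\otimes\mu^e)}{\Ad^S(\sigma_1)\Ad^S(\sigma_2)},$$
where $e=0,1,-1$ in the three cases. At an unramified place $I_v$ is non-zero on spherical vectors.
\item Let $\sigma$ be an automorphic representation of $G_1^-$ with generic parameter, and $\Lambda$ a generic parameter of dimension $n+2$. Let $\Sigma=\otimes\Sigma_v$ be an irreducible representation of $G'(\A)$ such that each $\Sigma_v$ is tempered with base change $\Lambda_v$. If $I_v\neq0$ on $\Sigma_v\otimes\sigma_v$ for all $v$ and $L(\hf,\Lambda\times\sigma)\neq0$, then $\Sigma$ is cuspidal automorphic.
\end{enumerate}
\end{thm}

In (2), the first cited theorem gives a cuspidal pair with these parameters and non-zero period on some relevant pair of unitary groups. By \cite{BP16,BP20} each tempered local Vogan packet has only one distinguished member, so this pair is $(\Sigma,\sigma)$. We allow $m_2=0$ in (1). The formula is then trivial for $m_1\leq1$, and for $m_1=2$ it is the Rankin--Selberg formula for the Petersson norm on $\U(1,1)$.

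\begin{lemma}\label{glob}
Let $v_0$ be a prime split in $K$.
\begin{enumerate}
\item Let $\sigma$ be a tempered automorphic representation of $G_1$. There is an automorphic representation $\rho$ of $G$, supercuspidal at $v_0$, such that $\mP\neq0$ on $\sigma\otimes\rho$.
\item Let $\Sigma$ be a tempered cuspidal representation of $G'$. There are $t\in\Q^\times$ and an automorphic representation $\sigma'$ of $G^-$, supercuspidal at $v_0$, such that $\mP\neq0$ on $\Sigma\otimes\sigma'\otimes\ov{\omega^-}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the method of \cite{Pra}. By weak approximation, any non-zero vector at $v_0$ can be completed to a pure tensor whose value at the identity is non-zero.

(1) As $\sigma_{v_0}$ is generic, every supercuspidal representation of $\GL_n(\Q_{v_0})$ is a quotient of it. So the cuspidal summand of its restriction to $\GL_n(\Q_{v_0})$ in the Bernstein decomposition is non-zero. Complete a vector of this summand to $\varphi$ with $\varphi(1)\neq0$. The restriction of $\varphi$ to the compact space $[G]$ pairs non-trivially with some $\rho$. Then $\rho_{v_0}^\vee$ is a quotient of the cuspidal summand.

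(2) For $b\in\Q_{v_0}^\times$ the $(\mZ,\psi(b\,\cdot))$-coinvariants of $\Sigma_{v_0}$ have the form $M_b\otimes\omega^-$, where $M_b$ is a representation of $\GL_n(\Q_{v_0})$. By genericity $M_1$ contains the Gelfand--Graev representation, so its cuspidal summand $M_1^{\rm c}$ is non-zero. Take $\varphi_1\in\Sigma_{v_0}$ with non-zero image in $M_1^{\rm c}\otimes\omega^-$. It is fixed by an open subgroup of the torus $\mm(\diag(\Q_{v_0}^\times,I_n))$. Hence its image lies in $M_b^{\rm c}\otimes\omega^-$ for all $b\in1+L$, where $L$ is a small lattice. The vector $\int_{L^\vee}\psi(-z)z\varphi_1dz$ has the same images for $b\in1+L$, up to a non-zero constant, and image zero for all other $b\in\Q_{v_0}$.

Complete this vector to $\varphi$ with $\varphi(1)\neq0$. Some Fourier coefficient of $\varphi$ along $\mZ$ is non-zero at $1$, and its index $t$ lies in $1+L$. The theta functions span the functions on $[\mN']$ with central character $\psi(t\,\cdot)$. So this coefficient has a non-zero period against some $\sigma'\otimes\ov{\omega^-}$, and $\sigma'^\vee_{v_0}$ is a quotient of $M_t^{\rm c}$.
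\end{proof}

\subsection{The main identity}
For $\Phi\in\Pi_n$ and a function $\varphi$ on $[G]$ define
$$(T_\Phi\varphi)(g)=\chi_n(\det g)^{-1}\int_{[G]}F_\Phi((g,h))\varphi(h)\,dh.$$

\begin{thm}\label{pullback}
Let $\sigma$ be an automorphic representation of $G$ with generic parameter. Then $T_\Phi\sigma\subset\sigma$. Let $S\ni\infty$ be a finite set of places outside which the hypotheses of Proposition \ref{coinv}(3) hold. If $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\Phi^\circ$ and $\varphi\in\sigma$ is spherical outside $S$, then
$$\|T_\Phi\varphi\|^2=\frac{L^S(\hf,\sigma\times\tau_n)}{\Delta_n^S}\int_{G(\Q_S)}\langle(1,g)\Phi_S,\Phi_S\rangle\langle\sigma(g)\varphi,\varphi\rangle\,dg.$$
\end{thm}

\begin{proof}
The map $\Phi\otimes\varphi\mapsto\chi_nT_\Phi\varphi$ factors through $\otimes'_v\Theta_0(\sigma_v)$. If $\Theta_0(\sigma_\infty)=0$, then both sides vanish. Otherwise this product is the irreducible representation $\sigma\chi_n$. So $T_\Phi\sigma\subset\sigma$ by multiplicity one, and the formula holds with some constant $r(\sigma)\geq0$ in place of the ratio of $L$-values. By Proposition \ref{coinv}(3) it is enough to determine $r(\sigma)$ for one large $S$.

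We use induction on $n$, the case $n=0$ being trivial. Assume the theorem for $G$, and let $\sigma$ be a representation of $G_1$ with $\Theta_0(\sigma_\infty)\neq0$.

\emph{The auxiliary representation.} By Lemma \ref{glob}(1) we can choose $\rho$, supercuspidal at a split prime, with $\mP\neq0$ on $\sigma\chi_{n+1}\otimes\rho$. By Theorem \ref{GGP}(1) we have $L(\hf,\sigma\chi_{n+1}\times\rho)\neq0$, and $I_v\neq0$ on $\Theta_0(\sigma_v)\otimes\rho_v$ for all $v$. By Proposition \ref{seesaw}(1) there is an irreducible summand $\Sigma_v\subset\Theta_1(\rho_v)$ with $I_v\neq0$ on $\Sigma_v\otimes\sigma_v$. For almost all $v$ we take the spherical summand. Put $\Sigma=\otimes'\Sigma_v$. Its components have the base changes prescribed by
$$\Lambda=\tau_{n+1}\boxplus\BC(\rho\chi_{n+1}).$$
This is a generic parameter, since $\tau_{n+1}$ is nowhere supercuspidal. We define $c(\Sigma,\cdot)$ by means of $\Lambda$, whether or not $\Sigma$ is automorphic.

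For $\Phi\in\Pi_{n+1}$ and $\varphi\in\rho$ put
$$M(\Phi\otimes\varphi)(h)=\int_{[G]}F_\Phi((g,h))\varphi(g)\,dg,\qquad h\in G'(\A).$$
This is a cusp form, because $G'$ has rank one and the constant term of $F_\Phi$ along $\mZ$ is zero. The map $M$ factors through $\otimes'\Theta_1(\rho_v)$. On the vectors of $\Sigma$ which come from $\Phi^\circ\otimes\varphi^\circ$ outside $S$, it multiplies the product of the local inner products at $S$ by a constant $r(\Sigma)\geq0$. Set
$$\varkappa=\Delta_{n+2}^S\,\Ad^S(\rho)\,r(\Sigma)/\Ad^S(\Lambda).$$

\emph{The Bessel seesaw.} Take $y\in\Pi_{n+1}\otimes\rho\otimes\sigma$, unramified outside $S$, with $y_1\in\Sigma\otimes\sigma$ and $I_S(y_1)\neq0$. Integrate the function attached to $y$ over $[G]\times[G_1^-]$ in the two orders. Theorem \ref{GGP}(1) gives two expressions for the squared absolute value of the integral:
$$c(\sigma\chi_{n+1},\rho)\,r(\sigma)\,I_S(y_0)=c(\Sigma,\sigma)\,r(\Sigma)\,I_S(y_1).$$
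Here $I_S$ is formed with the local inner products on $\Theta_0$ and $\Theta_1$, and each expression is trivially valid when its constant $r$ is zero. We have $I_S(y_0)=I_S(y_1)$ by Proposition \ref{seesaw}(1), and
$$L^S(\hf,\Lambda\times\sigma)=L^S(\hf,\sigma\times\tau_{n+1})L^S(\hf,\sigma\chi_{n+1}\times\rho).$$
The last factor is non-zero, so for every large $S$
\begin{equation}\label{one}
r(\sigma)=\varkappa\,L^S(\hf,\sigma\times\tau_{n+1})/\Delta^S_{n+1}.
\end{equation}
If this $L$-value is zero we are done. Assume that it is not. We must show that $\varkappa=1$.

\emph{The Fourier--Jacobi seesaw.} Now $L(\hf,\Lambda\times\sigma)\neq0$, so $\Sigma$ is cuspidal automorphic by Theorem \ref{GGP}(2). Choose $t$ and $\sigma'$ as in Lemma \ref{glob}(2), and enlarge $S$ so that $t$ is a unit and $\sigma'$ is unramified outside $S$. By Theorem \ref{GGP}(1) we have $c(\Sigma,\sigma')\neq0$, and $I_S\neq0$ on $\Sigma\otimes\sigma'\otimes\ov{\omega^-}$. Take $y\in\Pi_{n+1}\otimes\rho\otimes\sigma'\otimes\ov{\omega^-}$, unramified outside $S$, such that $y_1$ lies in this space and $I_S(y_1)\neq0$.

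Integrate the function attached to $y$ over $[G]\times[J']$. If we integrate first over $[G]$, we get the period of $M(y_1)$. If we integrate first over $[\mN']$, then (\ref{globalFJ}) and the orthogonality of theta functions replace $y$ by the contraction of $R_ty$. The integral over $[G^-]$ is then the pullback operator in degree $n$ applied to $\sigma'$, and the integral over $[G]$ is the period on $\sigma'\chi_n\otimes\rho\otimes\omega^+$. Hence
$$c(\sigma'\chi_n,\rho)\,r(\sigma')\,I_S(y_0)=c(\Sigma,\sigma')\,r(\Sigma)\,I_S(y_1).$$
By Proposition \ref{seesaw}(2) and the product formula, $I_S(y_0)=I_S(y_1)$. In particular $\Theta_0(\sigma'_\infty)\neq0$. Since $\BC(\rho\chi_{n+1})=\BC(\rho\chi_n)\otimes\mu^2$, we have
$$L^S(\hf,\Lambda\times\sigma'\otimes\mu^{-1})=L^S(\hf,\sigma'\times\tau_n)L^S(\hf,\sigma'\chi_n\times\rho\otimes\mu),$$
and both factors are non-zero because $c(\Sigma,\sigma')\neq0$. It follows that
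$$r(\sigma')=\varkappa\,L^S(\hf,\sigma'\times\tau_n)/\Delta_n^S.$$
The induction hypothesis gives $\varkappa=1$, and (\ref{one}) completes the proof.
\end{proof}

\subsection{The adjoint operator}
From now on $n\geq1$ is fixed, and we write $\chi=\chi_n$ and $H=H_n$. Let $\Pi_n^\natural$ be defined like $\Pi_n$, but with $\alpha_v$ and $\beta_v$ interchanged at every finite place. The following form of Theorem \ref{pullback} is free of complex conjugation.

\begin{cor}\label{bilinear}
Let $\sigma$ and $S$ be as in Theorem \ref{pullback}, with $\sigma$ of weight $\lambda$. Let $\Phi\in\Pi_n$ and $\Phi'\in\Pi_n^\natural$ be pure tensors equal to $\Phi^\circ$ outside $S$. On the vectors of $\sigma$ spherical outside $S$ we have
$$T_{\Phi'}T_\Phi=(-1)^{n\ell+|\lambda|}\frac{L^S(\hf,\sigma\times\tau_n)}{\Delta_n^S}\prod_{v\in S}c_v\,\sigma_v(\Phi_v')\sigma_v(\Phi_v).$$
\end{cor}

\begin{proof}
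Let $\epsilon=\diag(I_n,-I_n)$, so that $\epsilon(g,h)\epsilon=(h,g)$. At each place put
$$\Phi^\natural(B)=\chi_v(-1)^n\omega_{\pi,v}(\det B)\ov{\Phi(B)}.$$
For finite $v$ and $\Phi=\Phi_s$ this is the vector of $\Pi^\natural_{n,v}$ attached to the section $s^\natural(h)=\chi(\det h)\ov{s(\epsilon h\epsilon)}$. For $v=\infty$ we have $\ov{\Phi_Z}=\Phi_{-Z^*}$. In both cases it follows that $(h\Phi)^\natural=\chi(\det h)^{-1}(\epsilon h\epsilon)\Phi^\natural$. Also $(\Phi^\circ)^\natural=\Phi^\circ$. Globally $\Phi^\natural(B)=\ov{\Phi(B)}$ for rational $B$, so
$$F_{\Phi^\natural}(h)=\chi(\det h)\ov{F_\Phi(\epsilon h\epsilon)}.$$
This says that $T_{\Phi^\natural}$ is the adjoint of $T_\Phi$.

For finite $v$ we have $s^\natural((1,g))=\ov{s((1,g^{-1}))}$, so $\sigma_v(\Phi^\natural)=\sigma_v(\Phi)^*$. At $\infty$ we have $\ov{e_\zeta}=e_{\zeta^\dagger}$. Conjugating the factors $2\pi i$ in $P(\partial)$, we get $\sigma_\infty(e_P^\natural)=(-1)^{n\ell+|\lambda|}\sigma_\infty(e_P)^*$. Every $\Phi'$ has the form $\Phi''^\natural$, so the corollary follows from the polarized form of Theorem \ref{pullback} and Proposition \ref{coinv}(1).
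\end{proof}

\section{A $p$-adic interpolation of the Ikeda lift}\label{s5}

Let $p$ be an odd prime split in $K$. Fix an isomorphism $\C\cong\C_p$, let $\fp$ be the resulting prime of $K$, and let $\Oo$ be the valuation ring of $\C_p$. Taking $\fp$-components identifies $G(\Q_p)$, $H(\Q_p)$ and $\mS_n(\Q_p)$ with $\GL_n(\Q_p)$, $\GL_{2n}(\Q_p)$ and $M_n(\Q_p)$. After multiplying the entries of $A$ by norms we may assume that they are integers prime to $p$. Fix $N$ prime to $p$ and divisible by $2D_K\det A$, and let $S$ consist of $\infty$ and the primes dividing $Np$.

\begin{definition}\label{points}
Let $\mX$ be the set of triples $x=(f,\chi,(\alpha_q,\beta_q)_{q\mid N})$ such that $f$ is as in section \ref{s2}, $\chi$ satisfies (\ref{chi}), both are unramified outside $S$, and for $q\mid N$ the characters $\chi_q,\alpha_q,\beta_q$ have conductor dividing $N$. Let $x^\natural$ be obtained from $x$ by interchanging $\alpha_q$ and $\beta_q$. Let $\bT$ be the closure, for pointwise convergence, of the $\Z_p$-algebra generated by the following functions $\mX\to\Oo$:
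\begin{itemize}
\item the Hecke eigenvalues $a_q(f)$, for $q\nmid Np$;
\item $\alpha_q(y)|y|^{(1-k)/2}$ and $\beta_q(y)|y|^{(1-k)/2}$, for $q\mid N$ and $y\in\Q_q^\times$;
\item $\hat\chi(z):=\chi(z)|z|_K^{\ell/2}z_{\ov\fp}^{\ell}$, for finite ideles $z$ of $K$.
\end{itemize}
Let $\bT_\Oo$ be the ring of functions $\mX\to\Oo$ whose restriction to every finite set is an $\Oo$-linear combination of elements of $\bT$.
\end{definition}

Here $\hat\chi$ is the $p$-adic avatar of the algebraic character $\chi|\cdot|_K^{\ell/2}$. The functions of the second kind take unit values, being eigenvalues in the $p$-adic Galois representation of $f$. The ring $\bT$ is compact, and since $\mX$ is Galois stable we have $\bT_\Oo=\bT\hat\otimes\Oo$. By duality for lattices, a function $r$ lies in $\bT_\Oo$ if and only if it satisfies the \emph{Kummer congruences}: if a finite combination $\sum c_x[x]$ takes values in $\Oo$ on $\bT$, then $\sum c_xr(x)\in\Oo$.

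\begin{rem}
The weight and the conductor at $p$ are arbitrary, and no $U_p$-eigenvalue is chosen. Thus $\bT$ is the full $p$-adic Hecke algebra of these forms, with the values of $\hat\chi$ and the refinements at $N$ adjoined. It is not an ordinary or finite slope quotient. We refer to \cite{Loe} for the identification of such Hecke algebras with universal deformation rings.
\end{rem}

\subsection{$p$-adic modular forms and CM points}
Let $E$ be an elliptic curve over $\ov\Q$ with CM by the integers of $K$. Let $\Omega\in\C^\times$ and $\Omega_p\in\C_p^\times$ be the complex and $p$-adic periods of an invariant differential along the same generator of $H_1(E,\Z_{(p)})$, as in \cite{Kat}. Let $\mV$ be the ring of $p$-adic modular functions for $H$ over $\Oo$, that is, of functions on the ordinary Igusa tower of a sufficiently small tame level. We view a holomorphic form of weight $\ell$ as a function $F(Z,h)$ on $\mathbf H_n\times H(\A_f)$.

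\begin{thm}[Katz, Hida, Eischen]\label{geom}
Let $F$ be a holomorphic form of weight $\ell$, invariant under $\nn(M_n(\Z_p))$. Write $F(Z,\mm(a))=\sum c(B,a)e[\tr BZ]$ for $a\in\GL_n(\A_{K,f}^p)$.
\begin{enumerate}
\item For each polynomial $P$ there is $\theta_PF\in\mV[1/p]$ whose $q$-expansion at the cusp $\mm(a)$ is $\sum P(B)c(B,a)q^B$.
\item An element of $\mV[1/p]$ lies in $\mV$ if and only if its $q$-expansions at all these cusps have coefficients in $\Oo$.
\item If $h\in H(\A_f)$ and $h_p\in(G\times G^-)(\Q_p)\varsigma$, then $(Z_0,h)$ defines an $\Oo$-point of the Igusa tower, which depends only on $(G\times G^-)(\Q)h$. For $P$ homogeneous of degree $d$ the value of $\theta_PF$ at this point is
$$\left(\frac{2\pi i\,\Omega_p}{\Omega}\right)^{n\ell+2d}P(\partial)\Big[j(h_p,\zeta)^{-\ell}F(h_p\zeta,h)\Big]_{\zeta=0},$$
where $h_p$ is regarded as an element of $\GL_{2n}(\C)$.
\end{enumerate}
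\end{thm}

Part (2) is the $q$-expansion principle \cite[Chapter 8]{Hid}. By weak approximation the cusps $\mm(a)$ meet every component of every layer of the tower. Parts (1) and (3) are the main results of \cite{Eis}, which extend those of \cite{Kat} (see also \cite{EFMV,EHLS}).

We explain how (3) is written in our coordinates. The abelian variety at $(Z_0,h)$ is isogenous to $E^{2n}$. In the $\fp$-part of its homology, $V$ gives the Hodge filtration and $V^-$ gives the Tate module of the formal group. The matrix $h_p$ carries the standard decomposition of $\Q_p^{2n}$ to $V^-\oplus V$, and this is the Igusa structure. The resulting complex and $p$-adic bases of the differentials differ by $2\pi i\Omega_p/\Omega$. At such a point the $p$-adic and the Maass--Shimura operators agree, and in the coordinate $\zeta$ the latter are ordinary derivatives at $0$.

\subsection{The family}
Our choices at $S$ are modelled on those made for Eisenstein series in \cite{EHLS}. For $q\mid N$ let $U_q\subset G(\Q_q)$ be the principal congruence subgroup of level $q^m$, where $m$ is any integer large enough in terms of $N$. Put $U_q=G(\Z_q)$ for $q\notin S$, and $U^p=\prod_{q\neq p}U_q$. The Cayley transform $g\mapsto b=(1+g)^{-1}(1-g)(\delta A)^{-1}$ maps $U_q$ onto a lattice $L_q\subset\mS_n(\Q_q)$. For $x\in\mX$ and a locally constant function $\phi$ on $\GL_n(\Z_p)$, extended by zero, put
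$$\Phi_q(B)=\beta_q(\det B)\mathbf 1_{L_q^\vee}(B)\quad(q\mid N),\qquad\Phi_{p,\phi}(B)=\chi_\fp(\det B)^{-1}\phi(B),$$
and $\Phi_q=\Phi^\circ$ for $q\notin S$. At the primes not dividing $N$ we order $(\alpha_v,\beta_v)$ arbitrarily.

\begin{lemma}\label{zeta}
Let $\sigma_v$ be tempered.
\begin{enumerate}
\item For $q\mid N$ the vector $w_n\Phi_q$ is fixed by $U_q\times U_q$, and $\sigma_q(w_n\Phi_q)$ is $\vol(U_q)/\vol(L_q)$ times the projection onto $\sigma_q^{U_q}$.
\item For $u\in\GL_n(\Z_p)$ we have $(1,u)\varsigma\Phi_{p,\phi}=\varsigma\Phi_{p,\phi(\cdot\,u)}$, and $\sigma_p(\varsigma\Phi_{p,\phi})$ equals
$$\omega_{\pi,p}(-1)^n(\chi_\fp\alpha_p)(\det2\delta A)\,\gamma(\hf,\sigma_p\otimes\chi_\fp\beta_p,\psi_p^{-1})\int\phi(g)\sigma_p(g)\,dg.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The section attached to $w_n\Phi_q$ is supported on $P_n\sm{1&0\\L_q&1}$ and equals $\vol(L_q)^{-1}$ on $\sm{1&0\\L_q&1}$. The lower block row of $(1,g)$ is $\frac12[(1-g)(\delta A)^{-1},\ 1+g]$. As $m$ is large, the value of the section at $(1,g)$ is $\vol(L_q)^{-1}\mathbf 1_{U_q}(g)$. Both claims follow.

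(2) The first claim follows from (\ref{action}). In $\GL_{2n}(\Q_p)$ the representation $I_n(\xi_n)$ is induced from the characters $\chi_\fp\alpha_p$ and $\vartheta:=\chi_\fp\beta_p$ of the two blocks. The section $s$ attached to $\Phi_{p,\phi}$ is supported on the big cell, where $s(w_n\nn(-b))=\hat\phi_0(b)$. Here $\phi_0=\vartheta^{-1}(\det)\phi$, and the Fourier transform is taken with $\psi_p^{-1}$. Since $(1,g)\varsigma=\sm{\delta Ag&\delta A\\-g&1}$, we find
$$s((1,g)\varsigma)=\omega_{\pi,p}(-1)^n(\chi_\fp\alpha_p)(\det2\delta A)\,\vartheta(\det g)|\det g|^{-n/2}\hat\phi_0(g^{-1}).$$
Integrate against $\sigma_p(g)$ and replace $g$ by $g^{-1}$. The claim is now the functional equation of \cite{GJ} for $\sigma_p\otimes\vartheta$ at the point $\frac12$.
\end{proof}

Let $F_{x,\phi}(Z,h)$ be the holomorphic Ikeda lift attached to the finite vector $\Phi_{p,\phi}\otimes\bigotimes_{q\neq p}\Phi_q$. For a locally polynomial function $Q=\sum P_i\phi_i$ on $\GL_n(\Z_p)$ put $\mathcal F_x(Q)=\sum\theta_{P_i}F_{x,\phi_i}$.

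\begin{prop}\label{family}
The map $\mathcal F_x$ extends to a measure on $\GL_n(\Z_p)$ with values in $\mV$. If $Q:\GL_n(\Z_p)\to\Oo$ is continuous, then the value of $\mathcal F_x(Q)$ at a point as in Theorem \ref{geom}(3) lies in $\bT_\Oo$ as a function of $x$.
\end{prop}

\begin{proof}
By (\ref{action}) and the product formula, the $B$-th coefficient of $\mathcal F_x(Q)$ at $\mm(a)$ is zero unless $B\in\GL_n(\Z_p)$, and it is then $Q(B)$ times
\begin{equation}\label{coeff}
\hat\chi(\det a)\,\hat\chi_\fp(\det B)^{-1}\prod_{q\neq p}|\det B_q|_q^{(1-k)/2}\Phi_q(B_q),\qquad B_q=a_q^*Ba_q.
\end{equation}
We claim that (\ref{coeff}) lies in $\bT$. This is clear for the first two factors and for those at $q\mid N$. By (\ref{siegel}) the factor at $q\notin S$ is a polynomial over $\Z[1/q]$, independent of $x$, in $a_q(f)$ and $q^{k-1}\omega_{\pi,q}(q)$. By (\ref{chi}) the latter equals $\eta_q(q)^{n-1}q^{-n}\hat\chi_q(q)^{-1}$. This proves the claim.

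Theorem \ref{geom}(2) now shows that $\mathcal F_x(Q)\in\mV$ whenever $Q$ has values in $\Oo$, so $\mathcal F_x$ extends by continuity. It also shows that $\sum c_x\mathcal F_x(Q)\in\mV$ whenever $\sum c_x[x]$ is integral on $\bT$. Evaluating at the point gives the Kummer congruences.
\end{proof}

Note that (\ref{coeff}), and hence $\mathcal F_x$, does not depend on the orderings chosen at the primes not dividing $N$.

\section{The $p$-adic $L$-function}\label{s6}

Let $\mC$ be the Banach space of continuous functions $G(\Q)\backslash G(\A_f)/U^p\to\C_p$. A classical form $\varphi(g_\infty,g)$ of tame level $U^p$ is algebraic in $g_\infty$, so it makes sense for $g_\infty\in\GL_n(\C)$. Its avatar $\hat\varphi(g):=\varphi(g_p,g)$ lies in $\mC$.

Let $\mY$ be the set of automorphic representations $\sigma$ of $G$ with generic parameter, of some weight $\lambda_1\geq\dots\geq\lambda_n\geq0$, and with $\sigma^{U^p}\neq0$. There is no condition on $\sigma_p$. For $x\in\mX$ and $\sigma\in\mY$ put $\kappa=n\ell+2|\lambda|$ and
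\begin{multline}\label{value}
\mL(x,\sigma)=\left(\frac{\Omega_p}{\Omega}\right)^{2\kappa}(2\pi i)^{\kappa-n}\prod_{i=1}^n\Gamma(\nu_i+1)\Gamma(\nu_i+k)\\
\times\gamma(\hf,\sigma_p\times\pi_p\otimes\chi_\fp,\psi_p^{-1})\,L^S(\hf,\BC(\sigma)\times\BC(\pi)\otimes\chi).
\end{multline}
If all data are unramified at $p$, the $\gamma$-factor restores the Euler factor at $p$ and multiplies it by $L(\hf,\sigma_p\times\pi_p\otimes\chi_\fp)^{-2}$. For $n=1$ this is the factor found in \cite{BDP}.

\begin{thm}\label{main}
There are a constant $C\in\ov\Q^\times$, depending only on $A$, $p$ and $U^p$, and operators $\mathbf L_x$ $(x\in\mX)$ on $\mC$ of norm at most one, with the following properties.
\begin{enumerate}
\item If $\Psi\in\mC$ has values in $\Oo$ and $g\in G(\A_f)$, then $x\mapsto(\mathbf L_x\Psi)(g)$ lies in $\bT_\Oo$.
\item If $\sigma\in\mY$ and $\varphi\in\sigma^{U^p}$, then $\mathbf L_x\hat\varphi=C\,\mL(x,\sigma)\hat\varphi$ for all $x\in\mX$.
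\end{enumerate}
\end{thm}

\begin{proof}
By weak approximation we can choose representatives $y_1,\dots,y_d$ of $G(\Q)\backslash G(\A_f)/\GL_n(\Z_p)U^p$ with trivial component at $p$. Their stabilizers are trivial, as $U^p$ is small. Let $h_0\in H(\A_f)$ have components $\varsigma$ at $p$, $w_n$ at $q\mid N$, and $1$ elsewhere. For $\Psi\in\mC$ let $\Psi_j(u)=\Psi(y_ju^{-1})$ for $u\in\GL_n(\Z_p)$, and define
\begin{equation}\label{Tx}
(\mT_x\Psi)(g)=\hat\chi(\det g)^{-1}\sum_{j=1}^d\mathcal F_x(\Psi_j)\big(Z_0,(g,y_j)h_0\big).
\end{equation}
If the $\Psi_j$ are locally polynomial, this lies in $\mC$ by Theorem \ref{geom}(3) and Lemma \ref{zeta}(1). By Proposition \ref{family} and continuity, $\mT_x$ is an operator on $\mC$ of norm at most one which satisfies (1).

Let $z_0$ be the idele with components $\det(2\delta A)\in\Z_p^\times$ at $\fp$, its inverse at $\ov\fp$, and $1$ elsewhere. Set
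$$\mathbf L_x=\hat\chi(z_0)^{-1}\mT_{x^\natural}\mT_x.$$
On a finite subset of $\mX$ the restrictions of elements of $\bT_\Oo$ form a free $\Oo$-module, say with basis $r_i$. There we can write $\mT_x\Psi=\sum r_i(x)\Psi^{(i)}$, where the $\Psi^{(i)}\in\mC$ have values in $\Oo$. The involution $x\mapsto x^\natural$ preserves $\bT$, so (1) holds for $\mathbf L_x$.

For (2) we first compare $\mT_x$ with a classical pullback. For a function $Q=P\otimes\phi$ on the compact group $\mathcal K=G(\R)\times\GL_n(\Z_p)$ let
$$\Phi(Q)=e_P\otimes h_0\Big(\Phi_{p,\phi}\otimes\bigotimes_{q\neq p}\Phi_q\Big)\in\Pi_n,$$
and extend this linearly. By Lemmas \ref{arch} and \ref{zeta} we have $(1,u)\Phi(Q)=\Phi(Q(\cdot\,u))$ for $u\in\mathcal K$. Choose $P$ of type $\lambda$ with $\sigma_\infty(e_P)=1$, and let $\phi$ be the normalized characteristic function of an open subgroup fixing $\varphi$. Then
$$T_{\Phi(Q)}\varphi(g)=\frac2d\,\chi(\det g)^{-1}\sum_jF_{\Phi(Q_j)}((g,y_j)),$$
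where $2$ is the Tamagawa number and
$$Q_j(u)=\int_{\mathcal K}Q(uu')\varphi(y_ju')\,du'=\varphi(y_ju^{-1}).$$
The function $Q_j$ is a polynomial of degree $|\lambda|$ in $u_\infty$, and on the diagonal $u_\infty=u_p$ it equals $\hat\varphi_j$. Substituting $g_\infty=g_p$ and using Theorem \ref{geom}(3), we obtain
\begin{equation}\label{compare}
\mT_x\hat\varphi=\frac d2\left(\frac{2\pi i\,\Omega_p}\Omega\right)^\kappa\widehat{T_{\Phi(Q)}\varphi}.
\end{equation}
The map $\Phi\otimes\varphi\mapsto T_\Phi\varphi$ factors through the $\Theta_0(\sigma_v)$. So by Lemma \ref{zeta} the form $T_{\Phi(Q)}\varphi$ is a multiple of $\varphi$.

The same holds for $x^\natural$, where we take the opposite orderings at all primes. Thus Corollary \ref{bilinear} computes $\mT_{x^\natural}\mT_x\hat\varphi$. By Lemma \ref{zeta} the primes dividing $N$ contribute an algebraic constant, and $p$ contributes $c_p$ times
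$$(\chi_\fp^2\omega_{\pi,p})(\det2\delta A)\,\gamma(\hf,\sigma_p\times\pi_p\otimes\chi_\fp,\psi_p^{-1}).$$
The real place, together with the sign, contributes (\ref{blambda}). Since $\chi_\fp\omega_{\pi,p}=\chi_{\ov\fp}^{-1}$, we have
$$(\chi_\fp^2\omega_{\pi,p})(\det2\delta A)\cdot\det(2\delta A)^{-\ell}=\hat\chi(z_0).$$
Finally $\Delta_n^S$ is an algebraic multiple of $(2\pi i)^{n(n+1)/2}$. Multiplying these factors gives $C\,\mL(x,\sigma)$.
\end{proof}

\begin{cor}\label{Lp}
\
\begin{enumerate}
\item For each $\sigma\in\mY$ the function $L_p(\sigma):x\mapsto C\,\mL(x,\sigma)$ lies in $\bT_\Oo$.
\item Suppose that $\sigma,\sigma'\in\mY$ contain forms whose avatars have norm one and are congruent modulo $p^r$. Then $L_p(\sigma)\equiv L_p(\sigma')$ modulo $p^r\bT_\Oo$.
\item Let $\mathbf I$ be a compact $\Z_p$-algebra of $\ov\Z_p$-valued functions on a subset $\mY'\subset\mY$. Let $\Psi:G(\Q)\backslash G(\A_f)/U^p\to\mathbf I$ be continuous, and suppose that its specialization at each $\sigma\in\mY'$ is the avatar of a form in $\sigma$. Then for every $g$ the function $C\,\mL\cdot\Psi(g)$ on $\mX\times\mY'$ lies in $\bT_\Oo\hat\otimes\mathbf I$. In particular so does $C\,\mL$, if some $\Psi(g)$ is a unit.
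\end{enumerate}
\end{cor}

\begin{proof}
Scale $\hat\varphi$ to have norm one and choose $g$ with $\hat\varphi(g)\in\Oo^\times$. Then $L_p(\sigma)(x)=(\mathbf L_x\hat\varphi)(g)/\hat\varphi(g)$, which gives (1). For (2) apply Theorem \ref{main}(1) to $p^{-r}(\hat\varphi-\hat\varphi')$. In (3) membership is tested on finite subsets, as in Definition \ref{points}. On a finite subset of $\mY'$ write $\Psi=\sum i_j\Psi^{(j)}$, where the $i_j$ form a $\Z_p$-basis of the image of $\mathbf I$, and apply Theorem \ref{main}(1) to each $\Psi^{(j)}$.
\end{proof}

\begin{rem}
Part (3) applies to Hida families on $G$, and to the anticyclotomic twists of a fixed $\sigma$ of any slope. By (\ref{compare}) the operator $\mT_x$ itself acts on $\hat\varphi$ by a scalar, which defines an element of $\bT_\Oo$. Up to the unit $\hat\chi(z_0)$, the function $L_p(\sigma)$ is the product of this element and its image under $\natural$. This element plays the role of the square root in \cite{BDP}.
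\end{rem}

We end by showing that $L_p(\sigma)$ is not the zero function.

\begin{thm}\label{nonzero}
Assume that the prime-to-$p$ conductor of $\mu$ divides $N$, and let $\sigma\in\mY$. Let $k>n+1$ be even. Let $f_m$ be cuspidal eigenforms of level one and weights $k_m$, such that $k_m\to k$ in $\hat\Z$ and $a_q(f_m)\to1+q^{k-1}$ in $\C_p$, uniformly in $q\neq p$. Then
$$L(\hf,\BC(\sigma)\times\BC(\pi_{f_m})\otimes\mu^{k_m+n-1})\neq0$$
for all large $m$. Such sequences exist, and so $L_p(\sigma)\neq0$.
\end{thm}

\begin{proof}
Let $x_0$ denote the data $\chi=\mu^\ell$, $\alpha_v=|\cdot|^{(k-1)/2}$ and $\beta_v=\alpha_v^{-1}$. The recipes of section \ref{s5} still define sections $s_v\in I_n(\xi_n)$ at the finite places. As $\ell>2n$, the Siegel Eisenstein series
$$\sum_{\gamma\in P_n(\Q)\backslash H(\Q)}j(\gamma,Z)^{-\ell}\prod_vs_v(\gamma h_v)$$
converges absolutely. At $h=\mm(a)$ only the big cell contributes, because of the support of $s_p$. The archimedean Fourier integral is a non-zero constant times $\det B^{\ell-n}=\det B^{(k-1)/2}\prod_v\beta_v(\det B)$. So, after rescaling, the Fourier coefficients are $\phi(B)$ times the value of (\ref{coeff}) at $x_0$. We can therefore define $\mT_{x_0}$ by (\ref{Tx}), and (\ref{compare}) holds with the Eisenstein series in place of the Ikeda lift.

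Since $G$ is anisotropic, $G^-(\Q)$ acts simply transitively on $P_n(\Q)\backslash H(\Q)$. So the pullback unfolds to the product of the local doubling integrals, and we check that none of them vanishes. The places outside $S$ give $L^S(k/2,\BC(\sigma)\otimes\chi)$, an absolutely convergent Euler product. At $q\mid N$ Lemma \ref{zeta}(1) applies. At $p$ the proof of Lemma \ref{zeta}(2) gives a non-zero multiple of $\gamma(1-k/2,\sigma_p\otimes\chi_\fp,\psi_p^{-1})$. This is non-zero, because the poles of a tempered local $L$-factor have real part between $(1-n)/2$ and $0$. At $\infty$ the section takes at $(1,g)$ the value
$$P(\partial)\det(1-g\zeta)^{-\ell}|_{\zeta=0}=(2\pi i)^{-|\lambda|}(\ell)_\lambda P(g).$$
Hence $\mT_{x_0}\hat\varphi\neq0$ for $0\neq\varphi\in\sigma^{U^p}$.

Let $x_m\in\mX$ be given by $f_m$ and $\mu^{k_m+n-1}$, with the Satake parameters at $q\mid N$ ordered so that they converge to those of $x_0$. The generators of $\bT$ converge uniformly along $x_m$ to their values at $x_0$, and hence so do the coefficients (\ref{coeff}). By Theorem \ref{geom}(2) we get $\mT_{x_m}\hat\varphi\to\mT_{x_0}\hat\varphi$. So $\mT_{x_m}\hat\varphi\neq0$ for large $m$, and the central value is non-zero by (\ref{compare}) and Theorem \ref{pullback}. The other factors in (\ref{value}) never vanish, so $L_p(\sigma)(x_m)\neq0$.

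Finally, the critical $p$-stabilization of the Eisenstein series of weight $k$ is an overconvergent cusp form of slope $k-1$. So it is a point of the cuspidal eigencurve of tame level one \cite{CM}. It is a limit of points of weight $k+m!$ and the same slope. For large $m$ these are classical and $p$-old, and they provide the forms $f_m$.
\end{proof}

\end{document}
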